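\documentclass[11pt,reqno,a4paper,oneside]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage[T1]{fontenc}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\e}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dist}{dist}

\title[Recovery on a glide plane]{Recovery of screw dislocations on a glide plane: the sharp decay law under annihilation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study straight dislocations of both signs which move on a common glide plane and annihilate when they collide. The dynamics is deterministic, and the initial positions are independent and uniform. We prove that the density of survivors at time $t$ is asymptotic to $c\,t^{-1/3}$, with $0<c<\infty$, and that the rescaled survivors converge to a segregated random pattern. For a force $|x|^{-\lambda}$ with $\frac12<\lambda<2$, the same holds with exponent $1/(1+2\lambda)$. This confirms a 1996 prediction of Ispolatov and Krapivsky for $\lambda<1$ and corrects it for $1\le\lambda<2$. The main tool is a bound on the lifetime of dipoles which needs no separation hypothesis. It also gives the many-particle limit of the total dislocation density.
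\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A deformed crystal which is left to rest loses dislocations, because those of opposite sign attract, collide and cancel. This process is called \emph{recovery}, and its basic quantitative feature is the rate at which the dislocation density falls. The rate is a collective effect: the interaction has long range, and the survivors become strongly correlated.

Hudson and Morandotti \cite{HM17} estimated the collision time of two screw dislocations which are much closer to each other than to anything else. For dislocations on a single glide plane, van Meurs, Peletier and Po\v z\'ar \cite{vMPP22} continued the evolution through all collisions and found the many-particle limit of the \emph{net} density; see also \cite{FIM09,vMM19,vM23}. That limit does not count the dislocations, since dipoles are invisible in the net density, and it covers only the mean-field time scale. The densities of the two signs were recently studied numerically in a lattice model \cite{HJvM26}.

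The long-time problem is an old one in statistical physics. When the particles diffuse and exert no forces, fluctuations in the initial signs segregate the two species and slow the decay \cite{TW83}; this was proved by Bramson and Lebowitz \cite{BL91}. With long-range forces there are scaling arguments and simulations \cite{IK96,GRC97}. For deterministic motion on a line under a force $|x|^{-\lambda}$, Ispolatov and Krapivsky \cite{IK96} predicted the decay $t^{-1/(1+2\lambda)}$ if $\frac12<\lambda<1$ and $t^{-1/(2+\lambda)}$ if $\lambda>1$. They predicted a logarithmic correction at $\lambda=1$, which is the case of dislocations.

We know of no rigorous decay law for this dynamics. One obstacle is common to deterministic coarsening problems, where bounds are typically one-sided \cite{KO02}: the system has unstable equilibria of arbitrarily high density. Any upper bound on the density must show that the evolution does not linger near them. In this paper we determine
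\begin{itemize}
\item[(i)] how long dipoles can persist in an arbitrary configuration;
\item[(ii)] the asymptotic density of survivors, for random initial positions;
\item[(iii)] the limiting distribution of each of the two signs.
\end{itemize}

\subsection{Peach--Koehler forces and the slip function}

Screw dislocations at points $z_i\in\R^2$, with Burgers moduli $b_i\in\{-1,+1\}$, have renormalised energy $-\frac1{2\pi}\sum_{i<j}b_ib_j\log|z_i-z_j|$. If they lie on a line, then all forces are parallel to it. The line is therefore invariant under the gradient flow studied in \cite{HM17}, and also under the law of \cite{CG99} when it is a glide direction.

We consider $L$-periodic arrays on such a line, with equally many dislocations of each sign. After absorbing the factor $2\pi$ into time, the equations of motion are the case $\lambda=1$ of
\begin{equation}\label{ode}
\dot x_i=\sum_{j\ne i}b_ib_j\,k(x_i-x_j),\qquad
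k(x):=\lim_{M\to\infty}\sum_{|m|\le M}\frac{\sgn(x+mL)}{|x+mL|^{\lambda}} .
\end{equation}
The first sum runs over one period. Edge dislocations on one glide plane obey the same equations, and other values of $\lambda$ arise from fractional Peierls--Nabarro models \cite{PV15}. Throughout, $\frac12<\lambda<2$ and
\[
\nu:=\frac1{1+2\lambda}.
\]

The \emph{slip function} $u(t,\cdot)$ is the periodic, integer-valued step function which jumps by $b_i$ at $x_i(t)$. Its additive constant is fixed by $u(0,0)=0$, unless stated otherwise, and by continuity in time in $L^1_{\rm loc}$. We write $u^*$ and $u_*$ for the larger and the smaller one-sided value, and $\bar u$ for their mean. An integration by parts turns \eqref{ode} into
\begin{equation}\label{stress}
\dot x_i=-b_i\,\sigma[u](x_i),\qquad
\sigma[u](x):=\lambda\;\mathrm{p.v.}\!\int_\R\frac{u(x+z)-\bar u(x)}{|z|^{1+\lambda}}\dd z .
\end{equation}
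Thus a positive stress $\sigma$ moves a jump in the direction which raises $u$.

Colliding dislocations of opposite sign are removed. In terms of $u$, the evolution is restarted from the $L^1$ limit of the slip function. Appendix \ref{app} shows that this gives a unique global \emph{solution} for any distinct initial positions. There are finitely many collision times, and all positions have limits at those times. A collision only deletes plateaus of $u$: each closed plateau after it is a union of limits of plateaus of the same height before it. We write $N(t)$ for the number of dislocations per period at time $t$.

\subsection{Aims}

By the \emph{uniform ensemble} we mean $n$ positive and $n$ negative dislocations, placed independently and uniformly in a period of length $L=2n$. Our main result, Theorem \ref{thm:decay}, states that for this ensemble
\[
\frac{N(t)}{L}=c_\lambda\,t^{-\nu}\bigl(1+O(t^{-\kappa})\bigr)\qquad\text{in }L^1,
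\]
for some $c_\lambda\in(0,\infty)$ and $\kappa>0$, uniformly in $L\ge t^{2\nu+\alpha}$, where $\alpha>0$ is arbitrary. For dislocations the law is $c_1t^{-1/3}$, with no logarithm. Theorem \ref{thm:pattern} shows that on the length scale $t^{2\nu}$ the positive and negative survivors converge in law to two mutually singular random measures. Theorem \ref{thm:total} identifies the many-particle limit of each sign for general smooth initial densities.

All three rest on Theorem \ref{thm:dipoles}, which addresses (i). We shift the positive dislocations to the left and the negative ones to the right. By monotonicity, every survivor responds with a displacement of known sign. Nearby dislocations of opposite sign make this response grow exponentially. On the other hand, the shift preserves the uniform ensemble, so the total response is bounded on average. Hence dipoles cannot last long.

The comparison principle for \eqref{stress} and its link with viscosity solutions come from \cite{FIM09,vMPP22}, and we use the doubling of variables of \cite{CL83}. We prove the versions we need, because they must hold for periodic data and locally for very large slips. Our bound on the mean response is in the spirit of Russo's formula \cite{Rus81}. The functional which measures its growth is a discrete relative of the entropy used for dislocation densities in \cite{CEHMR10}.

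Section \ref{sec:prelim} contains the comparison estimates, and Section \ref{sec:main} the main theorems and their proofs. Section \ref{sec:examples} compares them with an explicit solution and with the earlier predictions. Section \ref{sec:concl} lists what remains open.

\section{Preliminaries and comparison estimates}\label{sec:prelim}

We fix $\frac12<\gamma<\gamma'<\min\{\lambda,1\}$ and write $\jb x:=(1+x^2)^{1/2}$. Constants $C$ depend only on $\lambda$ unless indicated otherwise. Bounds on step functions refer to both one-sided values.

\subsection{Comparison of two solutions}

\begin{lemma}\label{lem:gap}
Let $u$ and $v$ be solutions with the same period, and set
\[
d(t):=\inf\{|x-y|:\ u^*(t,x)>v_*(t,y)\}.
\]
If $d(0)>0$, then $d$ is nondecreasing. In particular, $u\le v$ at all times.
\end{lemma}

\begin{proof}
Since collisions only delete plateaus, $d$ has no downward jumps. Between collisions it is infinite or locally Lipschitz. Consider a time at which $0<d<\infty$ and $d$ is differentiable, and let $(x,y)$ be a minimiser. By reflection we may take $y=x-d$.

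Minimality gives $u(x-)\le v_*(y)<u^*(x)\le v(y+)$. All jumps have size one, so $u$ at $x$ and $v$ at $y$ jump upwards between the same two values. Minimality also gives $u(x+z)\le v(y+z)$ for almost every $z$. Hence $\sigma[u](x)\le\sigma[v](y)$. The distance between these two jumps bounds $d$ from above at nearby times, with equality at the present time. Therefore $\dot d=\sigma[v](y)-\sigma[u](x)\ge0$.
\end{proof}

\subsection{Estimates on the stress}

An \emph{$\e$-solution} is a function of the form $\e u(\e t,x)$, where $u$ is a solution of any period. Its jumps have size $\e$ and move according to \eqref{stress}. The negative of an $\e$-solution is again one. Given $r>0$, we set
\[
\hat u(x):=\max_{|a|\le r}u^*(x+a),\qquad
I_r[f](x):=\lambda\int_{|z|>r}\frac{f(x+z)-f(x)}{|z|^{1+\lambda}}\dd z .
\]

\begin{lemma}\label{lem:contact}
Let $u$ be an $\e$-solution at a fixed time, and let $\phi\in C^2(\R)$ satisfy $|\phi''|\le K$. Suppose that $\hat u-\phi$ attains its maximum at $x$, and that $p:=\phi'(x)\ne0$. Then $\xi:=x+r\sgn p$ is a jump of $u$ of sign $\sgn p$, with $u^*(\xi)=\hat u(x)$, and
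\begin{equation}\label{contact}
\sigma[u](\xi)\le I_r[\hat u](x)+CKr^{2-\lambda}+\e r^{-\lambda}.
\end{equation}
\end{lemma}

\begin{proof}
By reflection, let $p>0$, and put $m:=\hat u(x)$. Just to the left of $x$ we have $\hat u<m$. Hence $u^*\le m-\e$ on $[x-r,x+r)$, while $u^*(\xi)=m$. So $\xi$ is an upward jump and $\bar u(\xi)=m-\e/2$. Moreover,
\[
u(\xi+z)\le\hat u(x+z)\le m+pz+Kz^2/2 .
\]
By the first inequality, the region $|z|>r$ contributes at most $I_r[\hat u](x)+\e r^{-\lambda}$ to $\sigma[u](\xi)$.

For $0<z<r$, define
\[
S(z):=\frac{u(\xi+z)+u(\xi-z)-2\bar u(\xi)}{\e},\qquad P:=\frac{pz}\e,\qquad Q:=\frac{Kz^2}{2\e}.
\]
Since $u-m$ takes values in $\e\Z$, we have both
\[
S\le\lfloor P+Q\rfloor\quad\text{and}\quad
S\le\lfloor P+Q\rfloor+\lfloor Q-P\rfloor+1=\#\bigl(\Z\cap[P-Q,P+Q]\bigr).
\]
We must bound $\int_0^r\e S(z)z^{-1-\lambda}\dd z$. Where $z\ge p/K$, the first inequality gives $S\le3Q$, which contributes at most $CKr^{2-\lambda}$.

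Where $z<p/K$ we have $Q<P/2$. If an integer $j$ lies in $[P-Q,P+Q]$, then $j\ge1$ and $\frac23z_j<z<2z_j$, where $z_j:=j\e/p$. In addition, $|z-z_j|\le Kz^2/(2p)\le2Kz_j^2/p$. This region therefore contributes at most
\[
CK\,\frac\e p\sum_{j\ge1:\ z_j\le3r/2}z_j^{1-\lambda}\le CKr^{2-\lambda},
\]
because the $z_j$ have spacing $\e/p$ and $\lambda<2$.
\end{proof}

We use Lemma \ref{lem:contact} as follows. Suppose that $\phi\to\infty$ at infinity, and let $\Phi(t):=\max(\hat u(t,\cdot)-\phi)$. Then $\Phi$ is locally Lipschitz between collisions and has no upward jumps. Given a maximiser $x$, choose $\xi\in[x-r,x+r]$ with $u^*(\xi)=\hat u(x)$. If $\xi$ is a jump, let $x$ move rigidly with it, and otherwise keep $x$ fixed. This gives a lower bound for $\Phi$ at nearby times. At a time of differentiability we conclude that
\begin{equation}\label{envelope}
\dot\Phi=|p|\,\sigma[u](\xi),
\end{equation}
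where the right-hand side is read as zero if $p=0$.

\begin{lemma}\label{lem:growth}
Let $u$ be an $\e$-solution with $\e\le1$, and set
\[
M(x_0):=1+\sup_y\jb{y-x_0}^{-\gamma}|u(0,y)-u(0,x_0)| .
\]
Then $|u(t,y)-u(0,x_0)|\le CM(x_0)^2\jb{y-x_0}^\gamma$ for all $t\in[0,2]$ and $y\in\R$.
\end{lemma}

\begin{proof}
Write $M=M(x_0)$, and take $r=1$ and $\phi=u(0,x_0)+M\jb{\cdot-x_0}^\gamma$. Then $\Phi(0)\le M$ and $|\phi'|,|\phi''|\le M$. At a maximiser, $\hat u(x+z)-\hat u(x)\le M|z|^\gamma$, so $I_1[\hat u](x)\le CM$. Now \eqref{contact} and \eqref{envelope} give $\dot\Phi\le CM^2$. The lower bound follows by considering $-u$.
\end{proof}

The next lemma compares solutions with different jump sizes and periods, assuming only that their data agree on a large interval.

\begin{lemma}\label{lem:two}
There exist $B\ge20$ and $\delta_0>0$ with the following property. Let $\delta\le\delta_0$ and $R:=\delta^{-B}$. Let $u$ be an $\e$-solution and $v$ an $\e'$-solution, where $\e,\e'\le\delta^B$. Suppose that:
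\begin{enumerate}
\item for $f\in\{u,v\}$, $t\in[0,T]$, $|x|\le R$ and $y\in\R$,
\[
|f(t,y)|\le\delta^{-1}\jb y^\gamma,\qquad|f(t,y)-f(t,x)|\le\delta^{-1}\jb{y-x}^\gamma;
\]
\item $|u(0,x)-v(0,y)|\le3\delta$ whenever $|x|\le R$ and $|x-y|\le\delta^3$.
\end{enumerate}
Then $|u(t,x)-v(t,x)|\le C(1+T)\delta$ for $t\in[0,T]$ and $|x|\le1/\delta$.
\end{lemma}

\begin{proof}
Set
\[
K:=16\delta^{-7},\qquad r:=\delta^{15/(2-\lambda)},\qquad\beta:=\delta^8r^\lambda,\qquad\chi(x):=\beta\jb x^{\gamma'} .
\]
Choose $B$ and $\delta_0$ so that $\delta^B\le\beta$, $(6/\delta\beta)^{1/(\gamma'-\gamma)}\le R-1$ and $4r\le\delta^3$ for all $\delta\le\delta_0$. With $w:=-v$, define
\[
\Phi(t):=\max_{x,y}\Bigl\{\hat u(t,x)+\hat w(t,y)-\tfrac K2(x-y)^2-\chi(x)\Bigr\}.
\]

Suppose that $\Phi(t)>0$, and let $(x,y)$ be a maximiser. By (1),
\[
\tfrac K2(x-y)^2+\chi(x)\le\delta^{-1}\bigl(4\jb x^\gamma+2|x-y|^\gamma\bigr)\le6\delta^{-1}\jb x^\gamma+\tfrac K2(x-y)^2,
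\]
so $|x|\le R-1$. Comparing with the pair $(x,x)$ gives $\frac K2(x-y)^2\le\delta^{-1}\jb{x-y}^\gamma$, and hence $|x-y|\le\delta^3/2$. In particular, (2) implies $\Phi(0)\le3\delta$.

Put $p:=K(x-y)$ and $q:=\chi'(x)$, so that $|p|\le K$ and $|q|\le\beta$. We apply \eqref{contact} and the argument for \eqref{envelope} in each variable. At almost every time at which $\Phi>0$, this gives
\[
\dot\Phi\le|p+q|\,I_r[\hat u](x)+|p|\,I_r[\hat w](y)+CK\bigl(Kr^{2-\lambda}+\beta r^{-\lambda}\bigr).
\]
Comparing with the pairs $(x+z,y+z)$, we find
\[
I_r[\hat u](x)+I_r[\hat w](y)\le I_r[\chi](x)\le C\beta .
\]
The last step uses $|\chi''|\le\beta$ for $|z|\le1$, and $\gamma'<\lambda$ for $|z|>1$. By (1) we also have $|I_r[\hat u](x)|\le C\delta^{-1}r^{-\lambda}$. Therefore
\[
\dot\Phi\le C\bigl(K\beta+\beta\delta^{-1}r^{-\lambda}+K^2r^{2-\lambda}+K\beta r^{-\lambda}\bigr)\le C\delta .
\]
As $\Phi$ has no upward jumps, $\Phi\le C(1+T)\delta$ on $[0,T]$. Taking $x=y$ bounds $u-v$ from above. The same argument for $-u$ and $-v$ bounds it from below.
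\end{proof}

\subsection{Estimates for the uniform ensemble}

Let $u$ be the solution for the uniform ensemble. For $\e\le1$, the function
\begin{equation}\label{rescale}
u^\e(s,x):=\e\,u(\e^{-1/\nu}s,\e^{-2}x)
\end{equation}
is an $\e$-solution of period $\Lambda:=\e^2L$. We call it \emph{$\delta$-admissible} if $\e\le\delta^{2B}$ and $\Lambda\ge\delta^{-2B}$.

\begin{lemma}\label{lem:random}
For every $q<\infty$, the variables $M(x_0)$ associated with $u^\e$ are bounded in $L^q$, uniformly in $x_0$, $\e$ and $L$. Moreover, for $\delta\le\delta_0$, any two $\delta$-admissible systems $u^\e$ and $v$ can be coupled so that
\begin{equation}\label{couple}
\Bigl\|\sup_{0\le s\le2,\ |x|\le1/\delta}|u^\e(s,x)-v(s,x)|\Bigr\|_{L^2}\le C\delta .
\end{equation}
The same bound holds if $v$ is any copy of $u^\e$ with the same initial dislocations in $[-R-1,R+1]$, where $R=\delta^{-B}$.
\end{lemma}

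\begin{proof}
The process $u(0,y)/(1-y/L)$, $0\le y<L$, is a martingale, as for any uniform empirical process. Also, $u(0,y)$ is a sum of independent centred variables, bounded by one, whose total variance is at most $y$. The inequalities of Doob and Rosenthal, together with periodicity, give
\begin{equation}\label{osc}
\Bigl\|\sup_{|y-x|\le a}|u^\e(0,y)-u^\e(0,x)|\Bigr\|_{L^q}\le C_q\sqrt a\qquad\text{for }a\ge\e^2 .
\end{equation}
Summing over dyadic $a\ge1$ proves the first claim, since $\gamma>\frac12$.

We now check the hypotheses of Lemma \ref{lem:two} with $T=2$. Apply Lemma \ref{lem:growth} at each integer $x_0$ with $|x_0|\le R+1$. Markov's inequality with large $q$ shows that (1) fails with probability at most $C\delta^{16}$. Similarly, by \eqref{osc}, outside an event of probability $C\delta^{16}$ both initial data vary by at most $\delta$ within distance $2\delta^3$ of each point of the grid $\delta^3\Z\cap[-R,R]$. On the remaining event, (2) holds provided that the two initial data differ by at most $\delta$ on this grid. That is automatic in the last assertion of the lemma.

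To arrange it in general, we use two classical facts.
\begin{itemize}
\item The laws $\mathrm{Bin}(n,p)$ and $\mathrm{Poisson}(np)$ are at total variation distance at most $p$ \cite{BH84}. So, on any set of length at most $CR$, the rescaled initial dislocations are within total variation distance $CR/\Lambda$ of two independent Poisson processes of intensity $\e^{-2}/2$.
\item A sum of independent centred variables $X_j$, of total variance $\varsigma^2$, can be coupled to a centred Gaussian of that variance with mean error at most $\varsigma^{-2}\sum\E|X_j|^3$ \cite{Gol10}.
\end{itemize}
For the Poisson processes, the increments of the slip over the cells of the grid are independent. Split each cell into pieces of length between $\e^2/2$ and $\e^2$. The second fact then couples each increment to a Gaussian of variance $\delta^3$, with mean error $C\e$. We use the same Gaussians for both systems. The largest discrepancy on the grid then has mean at most $CR\delta^{2B-3}$, so it exceeds $\delta$ with probability at most $C\delta^{B-4}$.

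Thus Lemma \ref{lem:two} applies outside an event of probability $C\delta^{16}$. By Lemma \ref{lem:growth}, the supremum in \eqref{couple} has $L^4$ norm at most $C/\delta$. H\"older's inequality shows that the exceptional event contributes at most $C\delta^3$.
\end{proof}

\section{Main results}\label{sec:main}

\subsection{Dipoles are short-lived}

Let $0<\ell\le L$, and let $n_x^\pm(t)$ be the number of dislocations of each sign in $(x,x+\ell]$. We measure the number of dislocations which are paired off within distance $\ell$ by
\begin{equation}\label{defP}
P_\ell(t):=\frac2\ell\int_0^L\min\{n_x^+,n_x^-\}\dd x=N(t)-\frac1\ell\int_0^L|u(t,x+\ell)-u(t,x)|\dd x .
\end{equation}
Write $u(0,\cdot)=f^+-f^-$, where the nondecreasing step functions $f^\pm$ count the dislocations of each sign. For $h>0$, let $u_h$ be the solution with
\[
u_h(0,x)=f^+(x+h)-f^-(x-h).
\]
This moves each positive dislocation to the left by $h$, and each negative one to the right. Lemma \ref{lem:gap} applies to $u$ and $u_h$ with $d(0)\ge h$, so $u_h\ge u$.

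\begin{theorem}\label{thm:dipoles}
For any distinct initial positions, any $0\le t_1<t_2$, any $0<\ell\le L$ and any $W\ge1$,
\begin{equation}\label{dipoles}
\int_{t_1}^{t_2}P_\ell\dd t\le\frac{2\Theta}W+3\sqrt{L\,\ell^\lambda\,(t_2-t_1)\,N(t_1)\log W},
\end{equation}
where, with $h$ running through the reciprocals of the integers,
\[
\Theta:=\liminf_{h\to0}\frac1h\int_{t_1}^{t_2}\!\!\int_0^L(u_h-u)\dd x\dd t .
\]
For the uniform ensemble, $\E\Theta\le L(t_2-t_1)$.
\end{theorem}

The proof has three parts. We attach to each dislocation its response $w_i$ to the shift, capped at $W$, and show that $\sum_i\log(W/w_i)$ is dissipated by pairs of opposite sign. We then check that collisions do not increase this sum. Finally, we count the pairs and compute the mean response.

\begin{proof}
By shrinking the interval, we may assume that $t_1$ and $t_2$ are not collision times of $u$. For each dislocation of $u$, set
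\[
D_i:=\dist\bigl(x_i,\{(u_h)_*<u^*(x_i)\}\bigr),\qquad w_i:=\min\{D_i/h,W\}.
\]
By Lemma \ref{lem:gap}, $1\le w_i\le W$. Hence
\[
\Psi:=\sum_i\log(W/w_i)\quad\text{satisfies}\quad0\le\Psi\le N\log W .
\]
Away from the collision times of $u$, each $w_i$ is piecewise locally Lipschitz, and it can only jump upwards at a collision of $u_h$.

\emph{Step 1: between collisions.} For small $\eta>0$, let $T_\eta$ be $[t_1,t_2]$ with the $\eta$-neighbourhoods of the collision times of $u$ removed. On $T_\eta$ the dislocations of $u$ are uniformly separated. We take $h$ so small that $2Wh$ is less than this separation.

Let $\tilde u$ be obtained from $u$ by moving each $x_j$ to $x_j-b_jhw_j$. The definition of $D_j$ gives $u_h\ge\tilde u$. In particular,
\begin{equation}\label{area}
h\sum_jw_j\le\int_0^L(u_h-u)\dd x\qquad\text{on }T_\eta .
\end{equation}
Suppose that $w_i<W$. Since $u_h\ge u$, the distance $D_i$ is attained on the lower side of the jump $x_i$, at the point $y:=x_i-b_ihw_i$. There $u_h$ and $\tilde u$ have the same jump, so $\sigma[u_h](y)\ge\sigma[\tilde u](y)$. Recall that $\sigma[u](x_i)=-\sum_{j\ne i}b_jk(x_i-x_j)$, and similarly for $\tilde u$. A Taylor expansion gives, at almost every such time,
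\[
\dot w_i=\frac{\sigma[u_h](y)-\sigma[u](x_i)}h\ge\sum_{j\ne i}a_{ij}(w_j-b_ib_jw_i)-C_\eta h,
\]
where
\[
a_{ij}:=-k'(x_i-x_j)=\lambda\sum_{m\in\Z}|x_i-x_j+mL|^{-1-\lambda}.
\]
Here and in Step 2, constants may depend on $u$ and $W$, but not on $h$.

Let $A:=\{i:w_i<W\}$. Since $\dot w_i=0$ almost everywhere on $\{w_i=W\}$,
\[
\dot\Psi\le-\sum_{i\in A}\sum_{j\ne i}a_{ij}\Bigl(\frac{w_j}{w_i}-b_ib_j\Bigr)+C_\eta h .
\]
The pairs of equal sign have a nonnegative total in this double sum. Indeed, if both indices lie in $A$, the two orderings combine to $a_{ij}(w_j/w_i+w_i/w_j-2)\ge0$. If $j\notin A$, then $w_j/w_i\ge1$. Each pair of opposite sign contributes at least $a_{ij}$. Thus
\begin{equation}\label{diss}
\dot\Psi\le-\mathcal D+C_\eta h,\qquad\mathcal D:=\sum_{i\in A}\ \sum_{j:\,b_j=-b_i}a_{ij}.
\end{equation}

\emph{Step 2: across collisions.} Let $\tau$ be a collision time of $u$. Choose $\varrho>0$ so that the distinct limit positions at $\tau$ are more than $5\varrho$ apart. Let $x_i$ be a dislocation which is present after the collision, and let $J$ be the closed interval of radius $2\varrho$ about $x_i(\tau)$. For small $\eta$ and $|t-\tau|\le\eta$, all dislocations of $u$ are more than $\varrho$ from $\partial J$. Define
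\[
d_J(t):=\inf\{|x-y|:\ x\in J,\ u^*(t,x)>(u_h)_*(t,y)\}.
\]
Suppose that $d_J<Wh<\varrho$, and let $(x,y)$ be a minimiser. As $u\le u_h$, the function $u$ has a jump between $x$ and $y$, so $x$ is interior to $J$. The proof of Lemma \ref{lem:gap} then shows that $x$ and $y$ are matching jumps of $u$ and $u_h$, and that $u(x+z)\le u_h(y+z)$ for almost every $|z|<\varrho$. For $|z|>\varrho$ we use $u_h(y+z)\ge u(y+z)$. We obtain, almost everywhere on $\{d_J<Wh\}$,
\[
\dot d_J\ge-\lambda\int_{|z|>\varrho}\frac{|u(y+z)-u(x+z)|}{|z|^{1+\lambda}}\dd z\ge-Cd_J,
\]
with $C$ independent of $\eta$.

The function $\min\{d_J,Wh\}$ equals $h\min_{x_j\in J}w_j$, and it has no downward jumps. Hence
\[
\log\frac W{w_i(\tau+\eta)}\le\max_{x_j(\tau-\eta)\in J}\log\frac W{w_j(\tau-\eta)}+2C\eta .
\]
The intervals $J$ of different survivors are disjoint, so $\Psi(\tau+\eta)\le\Psi(\tau-\eta)+C\eta$. Together with \eqref{diss}, this yields
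\begin{equation}\label{budget}
\int_{T_\eta}\mathcal D\dd t\le N(t_1)\log W+C\eta+C_\eta h .
\end{equation}

\emph{Step 3: counting.} Let $m_x$ be the number of dislocations in $(x,x+\ell]$ with $w_i=W$. Then $\ell^{-1}\int_0^Lm_x\dd x\le W^{-1}\sum_iw_i$. The window $(x,x+\ell]$ contains at least $(\min\{n_x^+,n_x^-\}-m_x)_+^2$ of the pairs which appear in $\mathcal D$. Each such pair has $a_{ij}\ge\lambda\ell^{-1-\lambda}$, and it lies in the window for a set of $x\in[0,L)$ of measure at most $\ell$. Therefore
\[
\int_0^L\bigl(\min\{n_x^+,n_x^-\}-m_x\bigr)_+^2\dd x\le\lambda^{-1}\ell^{2+\lambda}\,\mathcal D .
\]
Since $2/\sqrt\lambda<3$, the Cauchy--Schwarz inequality gives
\[
P_\ell\le\frac2W\sum_iw_i+3\sqrt{L\ell^\lambda\mathcal D}.
\]
We integrate over $T_\eta$ and use \eqref{area}, \eqref{budget} and Cauchy--Schwarz in time. Letting $h\to0$ and then $\eta\to0$ proves \eqref{dipoles}.

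For the last assertion, let $\mathcal A_h:=\int_0^L(u_h(t,x)-u_h(0,x))\dd x$, with $u_0:=u$. With $n$ dislocations of each sign,
\begin{equation}\label{sumrule}
\int_0^L(u_h-u)(t,x)\dd x=2nh+\mathcal A_h-\mathcal A_0 .
\end{equation}
The range of a slip function can only shrink, so $|\mathcal A_h|\le nL$. Moreover, $\mathcal A_h$ is a fixed function of the shifted initial positions. The shift preserves the uniform ensemble, so $\E\mathcal A_h=\E\mathcal A_0$. Fatou's lemma completes the proof.
\end{proof}

\begin{remark}
Only $\log W$ appears in the last term of \eqref{dipoles}. Any polynomial bound on the mean response is therefore enough, and exact invariance under the shift is not essential. We use this in Theorem \ref{thm:total}.
\end{remark}

\subsection{The decay law}

\begin{theorem}\label{thm:decay}
Let $\frac12<\lambda<2$ and $\nu=1/(1+2\lambda)$. There exists $c_\lambda\in(0,\infty)$ with the following property. For every $\alpha>0$ there are $C,\kappa>0$ such that the uniform ensemble satisfies
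\begin{equation}\label{decay}
\E\Bigl|\,t^\nu\,\frac{N(t)}L-c_\lambda\Bigr|\le Ct^{-\kappa}\qquad\text{whenever }t\ge1\text{ and }L\ge t^{2\nu+\alpha}.
\end{equation}
\end{theorem}

The idea of the proof is to compare $N(t)$ with the variation of the slip, sampled on windows slightly shorter than $t^{2\nu}$. Theorem \ref{thm:dipoles} shows that little is lost in the sampling, and Lemma \ref{lem:random} shows that the sampled variation has a limit. Both statements hold over a range of window sizes. This forces the limit to stay bounded as the windows shrink.

\begin{proof}
We may assume that $\alpha\le\nu$ and that $t$ is large, and we allow constants to depend on $\alpha$. Set $\e:=t^{-\nu}$ in \eqref{rescale}, and define
\[
m(t):=t^\nu\,\frac{\E N(t)}L,\qquad e(s,\ell):=\E|u^\e(s,\ell)-u^\e(s,0)| .
\]

\emph{Step 1: a preliminary bound.} Let $t\ge2$, $0<\ell\le\Lambda$ and $0<\Delta\le\frac12$. Apply Theorem \ref{thm:dipoles} on $[(1-\Delta)t,t]$, with window length $\ell\e^{-2}$ and $W=\e^{-2}$. We take expectations, and use \eqref{defP}, translation invariance, Jensen's inequality and the monotonicity of $N$. Since $\nu(1+2\lambda)=1$, the result is
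\begin{equation}\label{sandwich}
\frac{e(1,\ell)}\ell\le m(t)\le\sup_{1-\Delta\le s\le1}\frac{e(s,\ell)}\ell+2\e+C\sqrt{\frac{\ell^\lambda\,m(t/2)\log t}\Delta}.
\end{equation}
By Lemmas \ref{lem:growth} and \ref{lem:random}, $e(s,\ell)\le C$ for $s,\ell\le1$. Taking $\ell=1$ and $\Delta=\frac12$ gives
\[
m(t)\le C+C\sqrt{m(t/2)\log t}\qquad\text{whenever }t\ge2\text{ and }t^{2\nu}\le L .
\]
Since $m(t)\le2$ for $t\le2$, induction over dyadic times yields
\begin{equation}\label{crude}
m(t)\le C\log(2+t)\qquad\text{whenever }t^{2\nu}\le L .
\end{equation}

\emph{Step 2: the sampled variation.} By \eqref{couple}, for each $\ell\in(0,1]$ the number $e(1,\ell)$ converges to a limit $g(\ell)$ as $\e\to0$ and $\Lambda\to\infty$. Moreover, $|e(1,\ell)-g(\ell)|\le C\delta$ for every $\delta$-admissible system. Define
\[
G(\ell):=\sup_{\ell\le\ell'\le1}\frac{g(\ell')}{\ell'},\qquad c_\lambda:=\lim_{\ell\to0}G(\ell)\in[0,\infty].
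\]
From now on $\delta:=t^{-\alpha/(2B)}$, so that $u^\e$ is $\delta$-admissible.

For $s\in[\frac12,1]$ we have $u^\e(s,x)=s^\nu u^{\tilde\e}(1,s^{-2\nu}x)$, where $\tilde\e:=s^{-\nu}\e$. The system $u^{\tilde\e}$ is $2\delta$-admissible. Consequently,
\[
\frac{e(s,\ell)}\ell\le s^{-\nu}G(\ell)+\frac{C\delta}\ell\qquad\text{for }\ell\le\tfrac12 .
\]

\emph{Step 3: finiteness of the limit.} The first inequality in \eqref{sandwich}, applied to all $\ell\in[\delta^{1/2},1]$, gives
\begin{equation}\label{lower}
m(t)\ge G(\delta^{1/2})-C\delta^{1/2}.
\end{equation}
In particular, $G(\delta^{1/4})\le C\log t$ by \eqref{crude}. In the second inequality of \eqref{sandwich}, take $\ell=\delta^{1/4}$ and $\Delta=\delta^{1/16}$. Then $\ell^\lambda/\Delta\le\delta^{1/16}$, while $\log t\le C\log(1/\delta)$. Hence
\begin{equation}\label{upper}
m(t)\le G(\delta^{1/4})+C\delta^{1/40}.
\end{equation}
Every small $\delta$ arises from some $t$ and $L$. So \eqref{lower} and \eqref{upper} imply
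\[
G(\ell^2)\le G(\ell)+C\ell^{1/10}\qquad\text{for all small }\ell .
\]
Iterating, we find that $c_\lambda<\infty$ and $0\le c_\lambda-G(\ell)\le C\ell^{1/10}$. Therefore
\begin{equation}\label{mean}
|m(t)-c_\lambda|\le C\delta^{1/40}.
\end{equation}

\emph{Step 4: positivity of the limit.} Lemmas \ref{lem:growth} and \ref{lem:random} give $\E|u^\e(1,x)-u^\e(0,x)|\le C$ for every $x$. For fixed $\ell>0$, the central limit theorem and \eqref{osc} give $e(0,\ell)\to\sqrt{2\ell/\pi}$. By \eqref{sandwich} and \eqref{mean},
\[
c_\lambda\ge\ell^{-1}\bigl(\sqrt{2\ell/\pi}-C\bigr),
\]
which is positive for large $\ell$.

\emph{Step 5: fluctuations.} Choose $\ell\in[\delta^{1/4},1]$ with $g(\ell)/\ell\ge G(\delta^{1/4})-\delta$, and set
\[
X:=t^\nu\frac{N(t)}L,\qquad Z_x:=|u^\e(1,x+\ell)-u^\e(1,x)|,\qquad Y:=\frac1{\ell\Lambda}\int_0^\Lambda Z_x\dd x .
\]
Then $X\ge Y$ by \eqref{defP}, and both have mean $c_\lambda+O(\delta^{1/40})$. It remains to bound the variance of $Y$.

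Let $\hat Z_x$ be the conditional expectation of $Z_x$ given the initial dislocations within distance $R+1$ of $x$. Apply the last assertion of Lemma \ref{lem:random} to a conditionally independent copy. This gives $\|Z_x-\hat Z_x\|_{L^2}\le C\delta$. Both variables are bounded in $L^4$.

If the neighbourhoods of $x$ and $y$ are disjoint modulo $\Lambda$, then the Poisson approximation in the proof of Lemma \ref{lem:random} applies to their union. The two sets of initial dislocations are thus within total variation distance $CR/\Lambda$ of being independent. It follows that
\[
|\mathrm{Cov}(Z_x,Z_y)|\le C\delta+C(R/\Lambda)^{1/2}\le C\delta .
\]
The remaining pairs $(x,y)$ form a fraction at most $CR/\Lambda$ of the total. Hence $\mathrm{Var}\,Y\le C\delta\ell^{-2}\le C\delta^{1/2}$, and
\[
\E|X-c_\lambda|\le\E(X-Y)+\E|Y-c_\lambda|\le C\delta^{1/40}.
\]
This is \eqref{decay}.
\end{proof}

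\subsection{The pattern formed by the survivors}

For the uniform ensemble, define random measures on $\R$ by
\[
\mu_t^\pm:=t^{-\nu}\sum_{i:\,b_i=\pm1}\ \sum_{m\in\Z}\delta_{t^{-2\nu}(x_i(t)+mL)} .
\]

\begin{theorem}\label{thm:pattern}
There is a stationary pair of random measures $(\mu^+,\mu^-)$, each of intensity $c_\lambda/2$, which are almost surely mutually singular and have the following property. For every $\alpha>0$, the pair $(\mu_t^+,\mu_t^-)$ converges in law to $(\mu^+,\mu^-)$, in the vague topology, as $t\to\infty$ with $L\ge t^{2\nu+\alpha}$.
\end{theorem}

\begin{proof}
By \eqref{mean}, the intensities converge to $c_\lambda/2$, so the family is tight. Let $(\mu^+,\mu^-)$ be a limit point, and put $\mu:=\mu^+-\mu^-$. The pair is stationary, and $\mu^++\mu^-$ has intensity at most $c_\lambda$ by Fatou's lemma.

We have $\mu_t^+-\mu_t^-=\partial_xu^\e(1,\cdot)$ with $\e=t^{-\nu}$. By \eqref{couple}, its integral against any smooth compactly supported function converges in law along the whole family. Hence the law of $\mu$ is the same for all limit points.

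Stationarity and finite intensity exclude atoms at fixed points. Thus $u^\e(1,\ell)-u^\e(1,0)$ converges in law to $\mu((0,\ell])$. These variables are bounded in $L^2$, so $\E|\mu((0,\ell])|=g(\ell)$ for $\ell\le1$. The intensity of $|\mu|$ is therefore at least $\sup_\ell g(\ell)/\ell=c_\lambda$.

Since $|\mu|\le\mu^++\mu^-$, equality holds almost surely. So $(\mu^+,\mu^-)$ is the Jordan decomposition of $\mu$, which determines its law. The two intensities are equal by the symmetry between the signs.
\end{proof}

\subsection{The total density in the many-particle limit}

We turn to the mean-field scaling of \cite{vMPP22}. Let $L=1$, and let $\rho^\pm$ be periodic probability densities of class $C^1$; their supports may overlap. Place $n$ dislocations of each sign independently with these densities. With $\e=1/n$, the function $v_n(s,x):=\e u(\e s,x)$ is an $\e$-solution.

\begin{theorem}\label{thm:total}
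The functions $v_n$ converge in probability, locally uniformly, to a deterministic function $U$ such that each $U(s,\cdot)$ has bounded variation over a period. For almost every $s>0$,
\[
\frac1n\sum_{i:\,b_i=\pm1}\delta_{x_i(s/n)}\longrightarrow\bigl(\partial_xU(s,\cdot)\bigr)^\pm\qquad\text{weakly, in probability,}
\]
where the right-hand sides are the positive and negative parts.
\end{theorem}

The first assertion is a periodic counterpart of the limits in \cite{vMPP22,vM23}. The new information is the second, which says that no dipoles remain hidden in the limit.

\begin{proof}
Let $\delta:=n^{-1/B}$ and $U_0(x):=\int_0^x(\rho^+-\rho^-)$. Call a configuration \emph{good} if $\|v_n(0,\cdot)-U_0\|_\infty\le\delta$. The empirical distribution functions converge uniformly at rate $n^{-1/2}$, so this event has probability tending to one. Since $|v_n|\le1$, Lemma \ref{lem:two} applies to any two good configurations of sizes $n'\ge n$, once $n$ is large. Hence there is a function $U$ such that
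\[
\|v_n(s,\cdot)-U(s,\cdot)\|_\infty\le C(1+s)\delta
\]
for every good configuration. Let $V(s)$ be the variation of $U(s,\cdot)$ over a period. By lower semicontinuity, $N(s/n)/n\ge V(s)-o(1)$ uniformly over good configurations. In particular, $V\le2$.

The shift by $h$ changes the law of the initial positions by at most $Cnh$ in total variation, where $C$ now depends on $\rho^\pm$. Since $|\mathcal A_h|\le n$, the identity \eqref{sumrule} gives $\E\Theta\le Cn^2(t_2-t_1)$. Apply Theorem \ref{thm:dipoles} on $[s'/n,s/n]$, with $\ell=\sqrt\delta$ and $W=n^2$. On good configurations,
\[
\frac1\ell\int_0^1|v_n(r,x+\ell)-v_n(r,x)|\dd x\le V(r)+C(1+r)\sqrt\delta,
\]
and the left-hand side never exceeds $2$. Since $\ell^\lambda\log n\to0$, we obtain
\[
\limsup_{n\to\infty}\frac{\E N(s/n)}n\le\frac1{s-s'}\int_{s'}^sV(r)\dd r\qquad\text{for }0<s'<s .
\]
At each Lebesgue point $s$ of $V$, it follows that $N(s/n)/n\to V(s)$ in probability. Along almost surely convergent subsequences, any weak limits of the two measures have difference $\partial_xU(s,\cdot)$ and total mass $V(s)$. They are therefore its positive and negative parts.
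\end{proof}

\section{Comparison with an explicit solution and with earlier predictions}\label{sec:examples}

\subsection{The alternating array}

Let $\lambda=1$. Place positive dislocations at the points $2j-h$ and negative ones at $2j-1+h$, where $j\in\Z$ and $0\le h<\frac12$. The array keeps period two. The width $d$ of each dipole solves $\dot d=-\pi\cot(\pi d/2)$, so
\[
\cos\frac{\pi d(t)}2=\sin(\pi h)\,\mathrm e^{\pi^2t/2}.
\]
For $h>0$, all dislocations vanish at time $2\pi^{-2}\log(1/\sin\pi h)$. As $d(0)\to0$, this is asymptotic to $d(0)^2/4$. Restoring the factor $2\pi$ gives $\pi d(0)^2/2$, the leading term of the two-body estimate in \cite{HM17}.

For $h=0$ the array is an equilibrium. Its slip takes only two values, and yet $N(t)=L$ for all time. So no comparison argument for the slip can, by itself, bound the number of dislocations.

For this equilibrium $P_2=L$, and on $[0,T]$ we have $\Theta=2\pi^{-2}L(\mathrm e^{\pi^2T/2}-1)$. For $T\ge1$, the best choice of $W$ in \eqref{dipoles} has $\log W$ of order $T$, and both sides are then of order $LT$. Theorem \ref{thm:dipoles} is thus sharp up to a constant, including the logarithm.

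\subsection{The exponent}

The exponent has a simple heuristic explanation. An interval of length $\ell$ initially carries a net charge of order $\ell^{1/2}$. This produces a stress of order $\ell^{1/2-\lambda}$, which transports dislocations across the interval in a time of order $\ell^{1/2+\lambda}$. At time $t$ the domains thus have length $t^{2\nu}$, and each contains about $t^\nu$ dislocations.

For $\lambda>1$, the force from a single neighbour is larger than this collective stress. At the typical spacing it has the size which leads to the exponent $1/(2+\lambda)$ of \cite{IK96}. Inside a domain, however, the forces from the two sides nearly cancel, and Lemma \ref{lem:contact} shows that the remainder is negligible for all $\lambda<2$. For $1<\lambda<2$, the decay in Theorem \ref{thm:decay} is accordingly slower than was predicted, and nothing special happens at $\lambda=1$.

\section{Concluding comments}\label{sec:concl}

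\subsection{On other interactions and geometries}

Both ends of the range of $\lambda$ appear in the proofs. We need $\lambda>\frac12$ so that distant fluctuations of the slip exert a finite stress; below this value, \cite{IK96} predicts a dependence on the size of the system. We need $\lambda<2$ in Lemma \ref{lem:contact}. Beyond that value we expect short-range repulsion to change the exponent, but we prove nothing about it.

Our arguments rely on the order structure of a single glide plane. They do not cover dislocations which move freely in two dimensions, where the density is predicted to decay like $1/t$ \cite{IK96}. In that setting even the continuation of the deterministic flow through multiple collisions is delicate; see the discussion in \cite{vMT26}.

\subsection{Summary}

We have found the decay law for randomly placed dislocations on a glide plane, proved that the number of survivors concentrates, and identified the limits of both signs at long times and in the mean-field regime. The constant $c_\lambda$ is the intensity of $|\mu|$ in Theorem \ref{thm:pattern}. We have not computed it, and we have not tried to optimise the rate $\kappa$.

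In view of \cite{BKM10,FIM09,vMPP22}, one should think of $\mu$ as $\partial_xU(1,\cdot)$, where $U$ solves $\partial_tU=|\partial_xU|\,\sigma[U]$ with Brownian initial data. Our proofs neither use nor establish this description.

\appendix
\section{Construction of the evolution}\label{app}

For the line and $\lambda=1$, a full well-posedness theory is given in \cite{vMPP22}. We give a short argument for the periodic problem.

From distinct initial positions, \eqref{ode} has a unique smooth solution on a maximal interval $[0,\tau)$. On this collision-free interval, the proof of Lemma \ref{lem:gap} applies to $u$ and $u+1$. It gives $d_0>0$ such that
\begin{equation}\label{sep}
u^*(t,x)\le u_*(t,y)+1\qquad\text{whenever }|x-y|<d_0\text{ and }t<\tau .
\end{equation}

Fix $x\in\R$, and let $d(t)$ be its distance from the nearest dislocation $x_i$. Suppose that $d>0$. By symmetry, assume that $x_i>x$ and $b_i=+1$. For $0<z<\min\{d,d_0\}$ we have $u(x_i-z)=\bar u(x_i)-\frac12$, while $u(x_i+z)\le\bar u(x_i)+\frac12$ by \eqref{sep}. These values of $z$ make a nonpositive contribution to $\sigma[u](x_i)$. Therefore, almost everywhere,
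\[
\dot d\ge-CN(0)\min\{d,d_0\}^{-\lambda}.
\]
So for each $\varrho>0$ there is $\eta>0$ with the following property: a point which is at distance at least $\varrho$ from all dislocations at time $t_0<\tau$ is not visited during $[t_0,t_0+\eta)\cap[0,\tau)$.

Suppose that $\tau<\infty$ and that some $x_i(t)$ has no limit as $t\uparrow\tau$. Then it sweeps across a fixed interval at times arbitrarily close to $\tau$. At every time, this interval contains a point whose distance from all dislocations is at least a fixed $\varrho>0$. Taking $t_0>\tau-\eta$ gives a contradiction.

Hence all positions converge, and at least two limits coincide modulo $L$. The $L^1$ limit of $u(t,\cdot)$ is a step function with fewer jumps, and these have size one by \eqref{sep}. Each of its closed plateaus is a union of limits of plateaus of the same height. We restart from this function, and after finitely many restarts the solution is global.

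\end{document}
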